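\documentclass[leqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Nklt}{\operatorname{Nklt}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\phi}{\varphi}
\title[K-stability for Fano complete intersections]{K-stability and K\"ahler--Einstein metrics for Fano complete intersections of small index}
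\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
\noindent
We prove that smooth Fano complete intersections of any given codimension and any given index are K-stable once their dimension is large enough. More precisely, let $X\subset\PP^{n+c}$ be a smooth Fano complete intersection of dimension $n$, codimension $c$ and index $r$. If $n\geq 24cr$, then $X$ is uniformly K-stable, and so it carries a K\"ahler--Einstein metric. No genericity is required of the equations. The main ingredient is an inequality between the log discrepancy and the expected vanishing order of a valuation whose center has small codimension. It is obtained by restricting linear systems to an iterated residual intersection of cones over the center.
\end{abstract}
\maketitle

\section{Introduction}
This paper deals with the existence of K\"ahler--Einstein metrics on smooth Fano complete intersections. By the work of Chen, Donaldson and Sun \cite{CDS} and Tian \cite{T15}, a K-stable Fano manifold carries such a metric. By Fujita \cite{F1}, Li \cite{Li}, Fujita and Odaka \cite{FO} and Blum and Jonsson \cite{BJ}, K-stability can be tested by a numerical criterion of Hilbert--Mumford type, in which valuations play the role of one-parameter subgroups. More precisely, we consider a smooth complex projective variety
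\[
X=\{f_1=\cdots=f_c=0\}\subset\PP^{n+c},\qquad \dim X=n,\qquad d_i:=\deg f_i\geq 2,
\]
with hyperplane class $H$. Then $-K_X=rH$, where $r=n+c+1-\sum d_i$. We assume that $r\geq1$ and we call $r$ the index of $X$. A divisorial valuation $v$ on $X$ has a log discrepancy $A(v)$ and an expected vanishing order $S(v)$ with respect to $H$ (see Subsection \ref{criterion}), and $X$ is uniformly K-stable if and only if
\[
\delta(X,H):=\inf_v\frac{A(v)}{S(v)}>r .
\]

It is a long-standing problem to decide whether every such $X$ is K\"ahler--Einstein. The first examples, due to Tian \cite{T87}, Nadel \cite{Na} and Arezzo, Ghigi and Pirola \cite{AGP}, have large finite groups of symmetries. As for statements about every smooth member of a family, Fujita \cite{F2} treated hypersurfaces of index one, Liu and Xu \cite{LX} cubic threefolds and Liu \cite{Liu} cubic fourfolds. Abban and Zhuang treated hypersurfaces of index two \cite{AZ1} and hypersurfaces of index $r$ and dimension $n\geq r^3$ \cite{AZ2}. In arbitrary codimension, Zhuang \cite{Zh} proved K-stability for $r=1$ and $n\geq10c$, by means of the criterion of Stibitz and Zhuang \cite{SZ} for birationally superrigid varieties. These results lead to the following question: given $c$ and $r$, are all smooth Fano complete intersections of codimension $c$, index $r$ and large dimension K-stable? They answer it when $c=1$ or $r=1$. To our knowledge it was open for every pair with $c\geq2$ and $r\geq2$.

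We give an affirmative answer for all $c$ and $r$, with a bound which is linear in each of them. We show that
\[
\delta(X,H)\geq\frac{2}{15}\Bigl\lfloor\frac{n}{3c}\Bigr\rfloor\qquad\text{whenever } n\geq24c
\]
(Theorem \ref{main}). Hence \emph{every smooth Fano complete intersection with $n\geq24cr$ is uniformly K-stable and admits a K\"ahler--Einstein metric} (Corollary \ref{KE}). In each codimension this covers a positive proportion of all Fano multidegrees. We do not solve the general problem, since the range $n<24cr$ is not covered, and for $r=1$ the constant in \cite{Zh} is better than ours.

The proof uses cones over a subvariety and their residual intersections with $X$. This construction goes back to Chow's moving lemma. Pukhlikov \cite{Pu} used it to bound multiplicities of cycles on hypersurfaces, and Suzuki \cite{Su} extended it to complete intersections. Our contribution is to use it to bound $S(v)$. If the center of $v$ has small codimension $k$, the residual variety is homologous to a multiple of a linear section, it moves enough to detect volumes on $X$, and it meets the center in the zero locus of $k$ \emph{linear} forms. On such a variety one can argue as on a projective space, using bases adapted to two filtrations as in \cite{AZ1}. The remaining valuations are reached through multiplier ideals, with the inequalities of de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM1,dFEM2} and the colength argument of Zhuang \cite{Zh}.

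The plan of the paper is the following.

Section \ref{prelim} collects the known facts on log canonical thresholds, multiplier ideals and K-stability that we need.

In Section \ref{residual} we construct the residual varieties and we estimate $S(v)$ for centers of small codimension (Theorem \ref{lowcodim}).

In Section \ref{stability} we treat arbitrary centers and we prove the main results.

In Section \ref{examples} we look at the families which are covered and at the sharpness of the estimates.

In Section \ref{final} we record what the method gives for arbitrary index.

\section{Preliminaries}\label{prelim}
We work over $\C$. By a valuation on a smooth variety $W$ we always mean $v=\ord_E$, where $E$ is a prime divisor on a smooth variety $W'$ with a proper birational morphism $W'\to W$. The center of $v$ is the image of $E$ in $W$, and $A(v)=1+\ord_E K_{W'/W}$. A set whose dimension is bounded by a negative number is empty.

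\subsection{Log canonical thresholds and multiplier ideals}
We refer to \cite[Chapter 9]{La} for the following facts. Let $W$ be smooth and let $\Delta$ be an effective $\Q$-divisor on $W$. The zero locus of the multiplier ideal $\JJ(W,\Delta)$ is denoted by $\Nklt(W,\Delta)$. It is the union of the centers of the valuations with $v(\Delta)\geq A(v)$, and each of its components is such a center. For every valuation $v$,
\begin{equation}\label{mult}
v(\JJ(W,\Delta))>v(\Delta)-A(v).
\end{equation}
If $W$ is projective and $L$ is a Cartier divisor such that $L-K_W-\Delta$ is ample, Nadel's vanishing theorem gives $H^i(W,\JJ(W,\Delta)\otimes\OO_W(L))=0$ for $i>0$.

We write $\lct_p$ for the log canonical threshold at a point $p$.

\begin{lemma}\label{pullback}
Let $\phi:W\to X$ be a morphism of smooth varieties and let $\fa\subset\OO_X$ be an ideal with $\fa\OO_W\neq0$. If $\phi(p)$ lies in the center of a valuation $v$ on $X$, then
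\[
\lct_p(\fa\OO_W)\,v(\fa)\leq A(v).
\]
The same holds for an effective $\Q$-divisor whose support does not contain $\phi(W)$.
\end{lemma}
\begin{proof}
The restriction theorem \cite[Theorem 9.5.1 and Example 9.5.8]{La} gives $\lct_p(\fa\OO_W)\leq\lct_{\phi(p)}(\fa)$, and $\lct_{\phi(p)}(\fa)\leq A(v)/v(\fa)$ by definition.
\end{proof}

\begin{theorem}[\cite{dFEM2}]\label{dfem}
Let $p$ be a smooth point of a variety $W$ of dimension $k$ and let $\fa\subset\OO_{W,p}$ be an $\mathfrak m_p$-primary ideal, with Hilbert--Samuel multiplicity $e(\fa)$. Then
\[
e(\fa)\geq\frac{k^k}{\lct_p(\fa)^k},\qquad \dim_\C\OO_{W,p}/\fa\geq\frac{k^k}{k!\,\lct_p(\fa)^k}.
\]
\end{theorem}

Let $W$ be a variety which is smooth at the generic point $\eta$ of a subvariety $Z$ of codimension $k$, and let $t_1,\ldots,t_k$ be a regular system of parameters of $\OO_{W,\eta}$. Given $0\neq g=g_0\in\OO_{W,\eta}$, we write inductively
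\[
g_{j-1}=t_j^{\nu_j(g)}g'_{j-1}\quad\text{in }\OO_{W,\eta}/(t_1,\ldots,t_{j-1}),
\]
where $t_j$ does not divide $g'_{j-1}$, and we let $g_j$ be the class of $g'_{j-1}$ modulo $t_j$. The map $\nu=(\nu_1,\ldots,\nu_k)$ satisfies $\nu(gh)=\nu(g)+\nu(h)$, and $\nu(g+h)\geq\min\{\nu(g),\nu(h)\}$ for the lexicographic order on $\N^k$.

\begin{lemma}\label{lex}
Let $b>0$. If $\nu_j(g)\leq b$ for all $j$, then $\lct_p(g)\geq1/b$ at a general point $p\in Z$.
\end{lemma}
\begin{proof}
Near $p$ the varieties $W_j=\{t_1=\cdots=t_j=0\}$ are smooth and $g_k$ is a unit. Let $0<\gamma<1/b$. If $(W_j,\gamma\dv g_j)$ is klt at $p$, then $(W_{j-1},W_j+\gamma\dv g'_{j-1})$ is plt at $p$ by inversion of adjunction \cite[Theorem 5.50]{KM}. Since $\gamma\nu_j(g)<1$, the pair $(W_{j-1},\gamma\dv g_{j-1})$ is klt at $p$. The result follows by descending induction on $j$.
\end{proof}

\subsection{The numerical criterion}\label{criterion}
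Let $X$ be a smooth projective variety of dimension $n$ with an ample divisor $H$. For a sheaf $\mathcal F$ we put $\mathcal F(m)=\mathcal F\otimes\OO_X(mH)$. Let $v=\ord_E$, with $E$ a divisor on $\pi:X'\to X$. We denote by $\fa_j(v)\subset\OO_X$ the ideal of functions with $v\geq j$, and we set
\[
S(v)=\frac1{H^n}\int_0^\infty\vol(\pi^*H-\lambda E)\,d\lambda,\qquad \delta(X,H)=\inf_v\frac{A(v)}{S(v)}.
\]
An $m$-basis type divisor is a $\Q$-divisor $\frac1{mN}\sum_{i=1}^N\dv s_i\sim_\Q H$, where $s_1,\ldots,s_N$ is a basis of $H^0(X,\OO_X(m))$.

\begin{theorem}[\cite{FO}, {\cite[Theorems A--C and Corollary 3.6]{BJ}}]\label{BJ}$\ $
\begin{enumerate}
\item Let $\delta_m$ be the infimum of the log canonical thresholds of the $m$-basis type divisors. Then $\lim_{m\to\infty}\delta_m=\delta(X,H)$.
\item For each $\epsilon>0$ and all large $m$, the inequality $v(D)\leq(1+\epsilon)S(v)$ holds for every $m$-basis type divisor $D$ and every valuation $v$.
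\item If $-K_X=rH$ with $r>0$, then $X$ is uniformly K-stable if and only if $\delta(X,H)>r$.
\end{enumerate}
\end{theorem}

\begin{definition}\label{defvol}
Let $\fb\subset\OO_X$ be a nonzero ideal such that $\fb(m)$ is globally generated, where $m\geq1$. Let $\mu:\widetilde X\to X$ be a projective log resolution of $\fb$, write $\fb\OO_{\widetilde X}=\OO_{\widetilde X}(-F)$ and let $P=m\mu^*H-F$. We put
\[
\theta(\fb,m)=\frac{P^n}{m^nH^n}.
\]
\end{definition}
Note that $P$ is base point free and that $\theta(\fb^l,lm)=\theta(\fb,m)$ for $l\geq1$.

\begin{lemma}\label{approx}
Let $v$ be a valuation and let $\epsilon>0$. There exist integers $m_0\geq1$ and $0=a_0<a_1<\cdots<a_q$, and nonzero ideals $\fb_i\subset\fa_{a_i}(v)$ with $\fb_i(m_0)$ globally generated, such that
\[
\sum_{i=1}^q\frac{a_i-a_{i-1}}{m_0}\,\theta(\fb_i,m_0)>S(v)-\epsilon .
\]
\end{lemma}
\begin{proof}
Choose rational numbers $0=\lambda_0<\cdots<\lambda_q$ such that each $\pi^*H-\lambda_iE$ is big and
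\[
\sum_i(\lambda_i-\lambda_{i-1})\vol(\pi^*H-\lambda_iE)>(S(v)-\epsilon)H^n.
\]
By Fujita's approximation theorem, in the form \cite[Theorem 11.4.11]{La}, the number $\vol(\pi^*H-\lambda_iE)/H^n$ is approximated arbitrarily well by $\theta(\fb_i,m_i)$, where $m_i\lambda_i$ is an integer and $\fb_i$ is the base ideal of $H^0(X,\fa_{m_i\lambda_i}(v)(m_i))$. Replacing the $\fb_i$ by powers, we may assume that all the $m_i$ are equal to some $m_0$. We take $a_i=m_0\lambda_i$.
\end{proof}

\subsection{Complete intersections}
From now on $V=\C^{n+c+1}$, $\PP(V)$ is the space of lines in $V$, and $X\subset\PP(V)$ is a smooth complete intersection of dimension $n$, defined by forms $f_1,\ldots,f_c$ of degrees $d_i\geq2$. The affine cone over a closed set $Y\subset \PP(V)$ is denoted by $\widehat Y$. Smoothness means that
\[
df(x)=(df_1(x),\ldots,df_c(x)):V\longrightarrow\C^c
\]
is onto for every $x\in\widehat X\setminus\{0\}$. By the Lefschetz hyperplane theorem,
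\begin{equation}\label{lefschetz}
H^{2j}(X,\Q)=\Q\cdot H^j\qquad\text{for }2j<n.
\end{equation}

\section{Residual Varieties and Expected Vanishing Order}\label{residual}
The Fano condition is not used in this section.

\subsection{Residual varieties}
Let $Z\subset X$ be an irreducible subvariety of dimension $z$, and let $k\geq1$ be an integer such that
\begin{equation}\label{range}
kc\leq z\leq n-k.
\end{equation}
The following is the iterated cone construction of \cite{Pu,Su}, written in coordinates. Fix $u=(u_1,\ldots,u_k)\in V^k$. For $(x,t)\in V\oplus\C^k$ we put $x_0=x$, $x_j=x_{j-1}+t_ju_j$ and
\[
g_{ij}(x,t)=\frac{f_i(x_j)-f_i(x_{j-1})}{t_j},\qquad 1\leq i\leq c,\quad 1\leq j\leq k.
\]
Each $g_{ij}$ is a form of degree $d_i-1\geq1$ in $(x,t)$, and
\begin{equation}\label{tzero}
g_{ij}(x,t)=df_i(x_{j-1})u_j\qquad\text{if }t_j=0.
\end{equation}

\begin{definition}
The residual variety of $Z$ with respect to $u$ is the reduced subscheme
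\[
R=\{[x:t]\in\PP(V\oplus\C^k):\ x\in\widehat Z,\ g_{ij}(x,t)=0\text{ for all }i,j\}.
\]
We denote by $Z_u$ the subscheme of $Z$ defined by the $kc$ equations $df_i(x)u_j=0$.
\end{definition}
By \eqref{tzero}, $Z_u$ is identified as a set with $R\cap\{t=0\}$.

\begin{lemma}\label{structure}
For general $u\in V^k$ the following hold.
\begin{enumerate}
\item The formula $\phi([x:t])=[x_k]$ defines a morphism $\phi:R\to X$ with $\phi^*\OO_X(1)=\OO_R(1)$, which restricts to the inclusion on $Z_u$.
\item $Z_u$ is nonempty, reduced and of pure dimension $z-kc$. It is irreducible if $z>kc$.
\item $R$ has pure dimension $z+k-kc$ and $\deg R=\deg Z_u$. It is irreducible if $z>kc$. At each generic point $\eta$ of $Z_u$ the ring $\OO_{R,\eta}$ is regular, and $t_1,\ldots,t_k$ is a regular system of parameters in a local trivialization of $\OO_R(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since $k+\dim\widehat Z\leq\dim V$, the vectors $u_j$ are independent and their span meets $\widehat Z$ only at $0$. Hence $x_k\neq0$ on $R$. Moreover $f_i(x_j)=f_i(x_{j-1})+t_jg_{ij}$, and so $x_j\in\widehat X$ for all $j$.

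(2) Since $df(x)$ is onto, the equations $df(x)u_j=0$ define a subbundle $\mathcal Z\subset Z\times V^k$ of corank $kc$, and $Z_u$ is the fiber of $\mathcal Z\to V^k$ over $u$. Every fiber is nonempty, because it is cut out on $Z$ by $kc\leq z$ forms of positive degree. As $\mathcal Z$ is integral and the characteristic is zero, the general fiber is reduced of pure dimension $z-kc$.

Assume $z>kc$ and let $Z'\to Z$ be the normalization. The pullback of $\mathcal Z$ to $Z'$ is normal, and so the preimage of $Z_u$ in $Z'$ is normal for general $u$. It is the common zero locus of fewer than $z$ sections of positive powers of a globally generated ample line bundle, and so it is connected by \cite[Theorem 3.3.3]{La}. Hence it is irreducible, and so is $Z_u$.

(3) Let $R'$ be the scheme defined by the $g_{ij}$ in the $(z+k)$-dimensional variety $\{[x:t]:x\in\widehat Z\}$. Then $R=R'_{\rm red}$ and $R'\cap\{t=0\}=Z_u$ as schemes. A component $C$ of $R$ has dimension at least $z+k-kc\geq k$, and so it meets $\{t=0\}$ in dimension at least $\dim C-k$. By (2), $\dim C=z+k-kc$ and $C$ contains a component of $Z_u$. The ring $\OO_{R',\eta}$ has dimension $k$, and its quotient by $(t_1,\ldots,t_k)$ is a field. Therefore it is regular and equal to $\OO_{R,\eta}$. In particular a single component of $R$ passes through $\eta$, which proves irreducibility when $z>kc$. Finally, the linear space $\{t=0\}$ meets $R$ properly and with multiplicity one along each component of $Z_u$. Hence $\deg R=\deg Z_u$.
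\end{proof}

The next lemma says that $R$ moves freely away from $Z$.

\begin{lemma}\label{moving}
Let $Y\subset X$ be closed. For general $u\in V^k$ we have
\[
\dim\phi^{-1}(Y)\leq\max\{\dim R-\codim_XY,\ \dim(Y\cap Z)-kc\}.
\]
\end{lemma}
\begin{proof}
Restricting the bundle $\mathcal Z$ to $Y\cap Z$, we get $\dim(Y\cap Z_u)\leq\dim(Y\cap Z)-kc$ for general $u$. It remains to study the points with $t\neq0$. For $y\in\widehat X\setminus\{0\}$ let
\[
\mathcal R_y=\{(u,x,t)\in V^k\times\widehat Z\times(\C^k\setminus\{0\}):\ g_{ij}(x,t)=0\text{ for all }i,j,\ x_k=y\}.
\]
We claim that
\begin{equation}\label{fiber}
\dim\mathcal R_y\leq k(n+2)+z-n.
\end{equation}
Consider the stratum on which $\{j:t_j\neq0\}$ is a given set $I=\{j_1<\cdots<j_l\}$, where $l\geq1$. Then $x_{j_l}=y$, and $u_j=(x_j-x_{j-1})/t_j$ for $j\in I$. Hence a point of the stratum is determined by
\begin{itemize}
\item the points $x\in\widehat Z$ and $x_{j_1},\ldots,x_{j_{l-1}}\in\widehat X$;
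\item the $l$ numbers $t_j$, $j\in I$;
\item the $k-l$ vectors $u_j$, $j\notin I$, which lie in $\ker df(x_{j-1})$ by \eqref{tzero}.
\end{itemize}
Where the points in the first item are all nonzero, each of these kernels has dimension $n+1$. The number of parameters is then at most
\[
(z+1)+(l-1)(n+1)+l+(k-l)(n+1)\leq k(n+2)+z-n.
\]
Where one of these points is zero, the first item loses at least $z+1$ parameters and the third gains at most $kc\leq z$. This proves \eqref{fiber}.

Therefore the union of the $\mathcal R_y$, for $y\in\widehat Y\setminus\{0\}$, has dimension at most $k(n+2)+z+1-\codim_XY$. Since $\dim V^k=k(n+c+1)$, its fiber over a general $u$ has dimension at most $\dim R+1-\codim_XY$. This fiber is the punctured affine cone over $\phi^{-1}(Y)\setminus Z_u$, and the result follows.
\end{proof}

\subsection{Centers of small codimension}
In this subsection $Z$ has codimension exactly $k$ in $X$, and $2kc<n$. Then \eqref{range} holds with $z=n-k>kc$. For general $u$ the varieties $Z_u$ and $R$ are irreducible, of dimensions $\rho-k$ and
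\[
\rho:=n-kc.
\]
For any given closed set $Y\subset X$ and general $u$, Lemma \ref{moving} becomes
\begin{equation}\label{proper}
\dim\phi^{-1}(Y)\leq\rho-\codim_XY.
\end{equation}

\begin{lemma}\label{restriction}
Let $\fb\subset\OO_X$ be a nonzero ideal with $\fb(m)$ globally generated, where $m\geq1$. For general $u$ we have
\[
\liminf_{l\to\infty}\frac{h^0(R,\fb^l\OO_R(lm))}{h^0(R,\OO_R(lm))}\geq\theta(\fb,m).
\]
\end{lemma}
\begin{proof}
Let $\mu$ and $P$ be as in Definition \ref{defvol}. For $i\geq1$ the closed set $Y_i=\{x\in X:\dim\mu^{-1}(x)\geq i\}$ has codimension at least $i+1$, and $\mu$ is an isomorphism over $X\setminus Y_1$. We choose $u$ so that \eqref{proper} holds for the $Y_i$ and for the zero locus of $\fb$. Then $\fb\OO_R\neq0$, and the part of $R\times_X\widetilde X$ lying over $Y_1$ has dimension at most $\rho-1$. Hence $R\times_X\widetilde X$ has exactly one component $\widetilde R$ of dimension $\rho$, the others have smaller dimension, and $\widetilde R\to R$ is birational.

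Let $\psi:\widetilde R\to\widetilde X$ be the projection. The refined pullback $\mu^![R]$ is a $\rho$-cycle class on $R\times_X\widetilde X$ which agrees with $[\widetilde R]$ over $X\setminus Y_1$, and so it equals $[\widetilde R]$. Refined pullback commutes with proper push-forward \cite[Section 6.6]{Fu}. Thus
\[
\psi_*[\widetilde R]=\mu^*\phi_*[R].
\]
By \eqref{lefschetz}, $\phi_*[R]$ is homologous to $\frac{\deg R}{H^n}H^{n-\rho}$. The divisors $P$ and $\mu^*H$ are nef and $m\mu^*H-P$ is effective. Therefore
\[
(\psi^*P)^\rho=\frac{\deg R}{H^n}\,P^\rho\cdot(\mu^*H)^{n-\rho}\geq\frac{\deg R}{H^n}\,\frac{P^n}{m^{n-\rho}}=m^\rho\deg R\cdot\theta(\fb,m).
\]
The morphism $\widetilde R\to R$ factors through the blow-up $R^+$ of $\fb\OO_R$, and $\psi^*P$ is the pullback of the globally generated line bundle $P^+=\fb\OO_{R^+}(m)$. For large $l$ we have $H^0(R,\fb^l\OO_R(lm))=H^0(R^+,lP^+)$ by \cite[Lemma 5.4.24]{La}. By the asymptotic Riemann--Roch theorem this space has dimension $(\psi^*P)^\rho\,l^\rho/\rho!+o(l^\rho)$. Since $h^0(R,\OO_R(lm))\sim\deg R\,(lm)^\rho/\rho!$, the result follows.
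\end{proof}

The following inequality is the main ingredient of the paper.

\begin{theorem}\label{lowcodim}
Let $v$ be a valuation on $X$ whose center has codimension $k$, where $2kc<n$. Then
\[
A(v)\geq(n+1-kc)\,S(v).
\]
\end{theorem}
\begin{proof}
Let $Z$ be the center of $v$ and let $\epsilon>0$. Take $m_0$, $a_i$ and $\fb_i$ as in Lemma \ref{approx}. Choose $u$ so that Lemma \ref{structure} holds and Lemma \ref{restriction} holds for $\fb_1,\ldots,\fb_q$. Let $\eta$ be the generic point of $Z_u$. We trivialize $\OO_R(1)$ near $\eta$ and define $\nu$ by means of $t_1,\ldots,t_k$, as in Lemma \ref{lex}.

For each $j\geq0$ choose a space $B_j$ of forms of degree $j$ on $V$ which maps isomorphically onto the degree $j$ part of the homogeneous coordinate ring of $Z_u$. Since $\deg Z_u=\deg R$, we have $\dim B_j\sim\deg R\cdot j^{\rho-k}/(\rho-k)!$. Put
\[
M_m=\sum_{\alpha\in\N^k,\ |\alpha|\leq m}t^\alpha B_{m-|\alpha|}\subset H^0(R,\OO_R(m)).
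\]
The nonzero elements of $B_j$ are units at $\eta$. Hence $\nu=\alpha$ on the nonzero elements of $t^\alpha B_{m-|\alpha|}$, and the sum is direct. Comparing sums with integrals over a simplex, we get
\begin{equation}\label{asymptotics}
\dim M_m\sim\deg R\,\frac{m^\rho}{\rho!},\qquad
b_m:=\sum_{|\alpha|\leq m}\alpha_1\dim B_{m-|\alpha|}\sim\deg R\,\frac{m^{\rho+1}}{(\rho+1)!}.
\end{equation}
In particular $M_m$ has codimension $o(m^\rho)$ in $H^0(R,\OO_R(m))$.

Let $m=lm_0$. Define $M_m=G_0\supset G_1\supset\cdots\supset G_q$ by
\[
G_i=\{s\in M_m:\ s\in\fa_{la_i}(v)\OO_{R,\eta}\}.
\]
Since $\fb_i^l\subset\fa_{la_i}(v)$, the space $G_i$ contains $M_m\cap H^0(R,\fb_i^l\OO_R(m))$. By Lemma \ref{restriction},
\begin{equation}\label{Gi}
\liminf_{l\to\infty}\frac{\dim G_i}{\dim M_m}\geq\theta(\fb_i,m_0).
\end{equation}

Two filtrations of a finite dimensional vector space always have a common adapted basis. We choose a basis of $M_m$ adapted both to $G_\bullet$ and to the filtration defined by $\nu$, and we let $\Pi\in\OO_{R,\eta}$ be the product of its elements. Exactly $\dim B_{m-|\alpha|}$ of these elements have $\nu=\alpha$. By symmetry in $\alpha_1,\ldots,\alpha_k$, we get $\nu(\Pi)=(b_m,\ldots,b_m)$. On the other hand,
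\[
\Pi\in\fa_{\Lambda_m}(v)\OO_{R,\eta},\qquad\text{where }\Lambda_m=\sum_{i=1}^ql(a_i-a_{i-1})\dim G_i.
\]
Let $p$ be a general point of $Z_u$. Then $R$ is smooth at $p$ and $\phi(p)\in Z$. Lemma \ref{lex} and Lemma \ref{pullback} give
\[
\frac{\Lambda_m}{b_m}\leq\Lambda_m\lct_p(\Pi)\leq\Lambda_m\lct_p(\fa_{\Lambda_m}(v)\OO_R)\leq A(v).
\]
By \eqref{asymptotics}, $b_m\sim m\dim M_m/(\rho+1)$. Letting $l\to\infty$ and using \eqref{Gi}, we obtain
\[
A(v)\geq(\rho+1)\sum_{i=1}^q\frac{a_i-a_{i-1}}{m_0}\,\theta(\fb_i,m_0)>(\rho+1)(S(v)-\epsilon).
\]
As $\epsilon$ is arbitrary, the theorem is proved.
\end{proof}

\subsection{Centers of large dimension}
The next proposition combines the multiplicity bound of \cite{Pu,Su} with Theorem \ref{dfem}, in the manner of \cite{dFEM1}. With the residual varieties at hand its proof is short, and we give it.

\begin{proposition}\label{ideal}
Let $k\geq1$ satisfy $k+kc\leq n$. Let $\fb\subset\OO_X$ be an ideal whose zero locus has codimension at least $k$, and assume that $\fb(m)$ is globally generated, where $m\geq1$. If the center of a valuation $v$ has dimension at least $kc$, then
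\[
k\,v(\fb)\leq m\,A(v).
\]
\end{proposition}
\begin{proof}
We may assume $v(\fb)>0$, so that the center of $v$ lies in the zero locus $Y$ of $\fb$. Let $Z$ be an irreducible subvariety of the center, of dimension $kc$. Then \eqref{range} holds. By Lemma \ref{structure}, for general $u$ the residual variety $R$ has pure dimension $k$, and $Z_u$ consists of $\deg R$ distinct smooth points of $R$. By Lemma \ref{moving}, $\phi^{-1}(Y)$ is finite. Hence $k$ general sections of $\fb(m)$ have finitely many common zeros on $R$. Their intersection multiplicity at $p\in Z_u$ is at least $e(\fb\OO_{R,p})$, and so B\'ezout's theorem gives
\[
\sum_{p\in Z_u}e(\fb\OO_{R,p})\leq m^k\deg R.
\]
Thus $e(\fb\OO_{R,p})\leq m^k$ for some $p\in Z_u$. By Theorem \ref{dfem}, $\lct_p(\fb\OO_R)\geq k/m$. Since $\phi(p)$ lies in the center of $v$, we conclude by Lemma \ref{pullback}.
\end{proof}

\section{K-stability and K\"ahler--Einstein Metrics}\label{stability}
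We now assume that $-K_X=rH$ with $r\geq1$ and that $n\geq24c$. We put
\[
k=\Bigl\lfloor\frac n{3c}\Bigr\rfloor,\qquad\sigma=n-kc,
\]
so that
\begin{equation}\label{numbers}
8\leq k\leq kc\leq\frac n3,\qquad \sigma\geq\frac{2n}3\geq16 .
\end{equation}
Theorem \ref{lowcodim} controls basis type divisors outside a subset of codimension $k$. The next two lemmas remove this subset in two steps.

\begin{lemma}\label{step1}
Let $D\sim_\Q H$ be an effective $\Q$-divisor such that $\Nklt(X,\sigma D)$ has codimension at least $k$. Then $\dim\Nklt(X,\frac k3D)<kc$.
\end{lemma}
\begin{proof}
Let $\fb=\JJ(X,\sigma D)$. By Nadel's theorem, $H^i(X,\fb(j))=0$ for $i>0$ and $j\geq\sigma$. Hence $\fb$ is $(\sigma+n)$-regular in the sense of Castelnuovo and Mumford, and $\fb(\sigma+n)$ is globally generated. Let $v$ be a valuation whose center has dimension at least $kc$. By \eqref{mult} and Proposition \ref{ideal},
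\[
\sigma\,v(D)<A(v)+v(\fb)\leq\frac{k+\sigma+n}{k}\,A(v)\leq\frac{3\sigma}k\,A(v),
\]
where we used $k+n\leq4n/3\leq2\sigma$. Therefore $\frac k3v(D)<A(v)$.
\end{proof}

The proof of the second lemma follows the method of \cite{Zh}.

\begin{lemma}\label{step2}
Let $D\sim_\Q H$ be an effective $\Q$-divisor with $\dim\Nklt(X,\frac k3D)<kc$. Then $(X,\frac{2k}{15}D)$ is log canonical.
\end{lemma}
\begin{proof}
Suppose that $(X,\frac{2k}{15}D)$ is not log canonical at a point $x$. Let $Y$ be the intersection of $X$ with $kc$ general hyperplanes through $x$. Then $Y\subset\PP^{\sigma+c}$ is a smooth complete intersection of dimension $\sigma$, it is not contained in the support of $D$, and $K_Y=(kc-r)H|_Y$. Put $D_Y=D|_Y$.

The hyperplanes through $x$ have no other base point. Hence $Y\setminus\{x\}$ misses $\Nklt(X,\frac k3D)$, and by Bertini's theorem $(Y,\frac k3D_Y)$ is klt outside $x$. By Lemma \ref{pullback}, $(Y,\frac{2k}{15}D_Y)$ is not log canonical at $x$. So there is a valuation $w$ on $Y$, with center $x$, such that $\frac{2k}{15}w(D_Y)>A(w)$. The ideal $\fc=\JJ(Y,\frac k3D_Y)$ has zero locus $\{x\}$, and by \eqref{mult}
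\[
w(\fc)>\frac k3\,w(D_Y)-A(w)>\frac32A(w).
\]
Thus $\lct_x(\fc)<2/3$. We have $\sigma^\sigma/\sigma!\geq(9/4)^\sigma$ for $\sigma\geq12$. Indeed, $12^{12}/12!>18000>(9/4)^{12}$, and passing from $\sigma$ to $\sigma+1$ multiplies the left-hand side by $(1+1/\sigma)^\sigma\geq9/4$. Theorem \ref{dfem} now gives
\begin{equation}\label{lower}
\dim_\C\OO_Y/\fc>\Bigl(\frac32\Bigr)^\sigma\frac{\sigma^\sigma}{\sigma!}\geq\Bigl(\frac{27}8\Bigr)^\sigma.
\end{equation}

Let $a=kc+\lfloor k/3\rfloor$. Since $r\geq1$, the divisor $aH|_Y-K_Y-\frac k3D_Y$ is ample. By Nadel's theorem $H^1(Y,\fc(a))=0$, and so $H^0(Y,\OO_Y(a))$ maps onto $\OO_Y/\fc$. As $Y$ is projectively normal,
\[
\dim_\C\OO_Y/\fc\leq\binom{\sigma+c+a}{a}\leq2^{\sigma+c+a}.
\]
By \eqref{numbers} and the assumption $c\leq n/24$,
\[
\sigma+c+a\leq n+\frac n{24}+\frac n9=\frac{83}{72}\,n\leq\frac{83}{48}\,\sigma<\frac74\,\sigma .
\]
Since $(27/8)^4>128=2^7$, this contradicts \eqref{lower}.
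\end{proof}

\begin{theorem}\label{main}
Let $X\subset\PP^{n+c}$ be a smooth Fano complete intersection of dimension $n\geq24c$. Then
\[
\delta(X,H)\geq\frac2{15}\Bigl\lfloor\frac n{3c}\Bigr\rfloor .
\]
\end{theorem}
\begin{proof}
Let $m$ be so large that Theorem \ref{BJ}(2) holds with $\epsilon=1/\sigma$, and let $D$ be an $m$-basis type divisor. Let $v$ be a valuation whose center has codimension $j<k$. Then $2jc<n$ and $n+1-jc>\sigma+1$. By Theorem \ref{lowcodim},
\[
\sigma\,v(D)\leq(\sigma+1)S(v)<A(v).
\]
Hence $\Nklt(X,\sigma D)$ has codimension at least $k$. By Lemma \ref{step1} and Lemma \ref{step2}, the pair $(X,\frac{2k}{15}D)$ is log canonical. Thus $\delta_m\geq2k/15$ for all large $m$, and the result follows from Theorem \ref{BJ}(1).
\end{proof}

\begin{corollary}\label{KE}
Let $X\subset\PP^{n+c}$ be a smooth Fano complete intersection of dimension $n$ and index $r$. If $n\geq24cr$, then $X$ is uniformly K-stable and admits a K\"ahler--Einstein metric.
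\end{corollary}
\begin{proof}
We have $\lfloor n/(3c)\rfloor\geq8r$, and so $\delta(X,H)\geq16r/15>r$. By Theorem \ref{BJ}(3), $X$ is uniformly K-stable. The metric exists by \cite{CDS,T15}.
\end{proof}

\section{Examples}\label{examples}
Let $c=2$. By Corollary \ref{KE}, every smooth intersection of two hypersurfaces which has index two and dimension at least $96$ is K\"ahler--Einstein. This applies, for instance, to all smooth complete intersections of type $(2,95)$ or $(48,49)$ in $\PP^{98}$. Tian's criterion \cite{T87} cannot be used for them, since a hyperplane section shows that the $\alpha$-invariant of $-K_X$ is at most $1/r$.

Fix $c$. The Fano multidegrees in dimension $n$ are the $c$-tuples of integers $d_i\geq2$ with $\sum(d_i-1)\leq n$. Corollary \ref{KE} applies to those with $\sum(d_i-1)\geq n+1-n/(24c)$. Counting lattice points in two homothetic simplices, we see that as $n\to\infty$ the proportion of multidegrees which are covered tends to
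\[
1-\Bigl(1-\frac1{24c}\Bigr)^c>1-e^{-1/24}>\frac1{25}.
\]

Finally, let $E$ be a smooth hyperplane section of $X$ and let $v=\ord_E$. Then $A(v)=1$ and $S(v)=\int_0^1(1-\lambda)^nd\lambda=1/(n+1)$. Hence $\delta(X,H)\leq n+1$. So for fixed $c$ the linear growth in Theorem \ref{main} is the correct one, and for $k=1$ the coefficient in Theorem \ref{lowcodim} differs from the best possible one by at most $c$.

\section{Final Remark}\label{final}
The restriction on the index comes from Lemma \ref{step1} and Lemma \ref{step2}, where we pass from the coefficient $\sigma$ to a coefficient of order $n/c$. For centers of small codimension there is almost no loss, and we get information in every index.

\begin{corollary}
Let $X\subset\PP^{n+c}$ be a smooth Fano complete intersection of index $r$, and let $v$ be a valuation with $A(v)\leq rS(v)$. Then the codimension $k$ of its center satisfies
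\[
kc\geq\min\Bigl\{\frac n2,\ \sum_{i=1}^c(d_i-1)\Bigr\}.
\]
\end{corollary}
\begin{proof}
Otherwise $2kc<n$ and $n+1-kc>n+1-\sum(d_i-1)=r$. Then Theorem \ref{lowcodim} gives $A(v)>rS(v)$.
\end{proof}

When $n<24cr$, our estimates do not rule out destabilizing valuations whose centers have larger codimension.

\end{document}
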